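\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs}
\usepackage[authoryear]{natbib}
\DeclareMathOperator{\E}{\mathbb{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Calibrated Coin Flipping:\\ Beating Majority by Information Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fair an $r$-round coin flip among $n$ parties can be when all but one of them may cheat. The majority protocol of 1985 has bias $O(n/\sqrt r)$. Unless $n$ is very small, no better protocol has been known against this many corruptions, and it has been open whether the linear dependence on $n$ is necessary.

We show that it is not. Under standard cryptographic assumptions, we construct a protocol with bias $\widetilde O(n^{3/4}/\sqrt r)$. Any constant bias can thus be reached in $\widetilde O(n^{3/2})$ rounds, where majority takes order $n^2$. The protocol keeps the random walk that underlies majority and redesigns the way its steps are disclosed. Each party receives a private signal that is a calibrated proxy for the step, so a coalition that profits from aborting leaves a trace in the signal of the honest party. The protocol responds by disclosing less.
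\end{abstract}

\section{Introduction}

A group of mutually distrustful parties wants to agree on a random bit. Cryptography can stop a cheater from lying, but it cannot stop him from leaving. A cheater who learns something about the outcome before the others can abort whenever he dislikes what he has learned, and the remaining parties must still produce a bit. \citet{cleve} showed that without an honest majority this gives every $r$-round protocol a bias of $\Omega(1/r)$.

The classical remedy is to decide the outcome slowly. In the \emph{majority protocol} of \citet{abcgm}, the parties flip about $r$ coins in sequence and output their majority. An abort cancels one coin, exposes one cheater, and shifts the outcome by about $1/\sqrt r$. With up to $n-1$ cheaters, the bias is $O(n/\sqrt r)$.

Better protocols have since been found for very few parties, and for the case in which a constant fraction of them is honest. For many parties and any number of corruptions, majority has remained the best protocol, as \citet[Section 1.5]{bhlt} record among their open problems. \citet{bhmo} proved that its factor $1/\sqrt r$ is essentially necessary when $n\ge r^{\Omega(1)}$. This left a gap of a factor $n$, and the question of whether majority is optimal.

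We treat this question as one of information design. In a study of advertising auctions, \citet{bdpz} hold the mechanism fixed and design only the signals that the participants receive. They require each signal to be \emph{calibrated}. Since this requirement concerns one participant at a time, the designer remains free to correlate the signals and to disclose different amounts to different participants. Partial, private and correlated disclosure then achieves what neither full disclosure nor no disclosure can. We disclose the steps of a random walk in a similar way.

In our protocol a step is first announced under a sum of private masks, one for each party, and the masks are opened afterwards. A coalition can veto the announcement, and the step is then lost. However, the coalition has seen the step only through the mask of the honest party. Lemma~\ref{lem:cal} shows that this mask, suitably scaled, is a calibrated proxy for the lost step. The expected profit from vetoing can therefore be read off a signal that survives the veto.

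Masks alone do not help, because a cheater can also profit by withholding his own. Proposition~\ref{pro:fixed} shows that with any common mask size, one of the two deviations is as profitable as an abort in the majority protocol. We therefore let the masks adapt. Each party starts with a tiny mask, and moves up a geometric ladder of mask sizes whenever its masks have been too strongly correlated with the vetoes.

Our main result, Theorem~\ref{thm:main}, gives an $r$-round protocol with bias
\[
O\!\left(\frac{n^{3/4}\,(\log r)^{1/4}\,(\log n)^{1/2}}{\sqrt r}\right)
\]
against $n-1$ corruptions. This improves on majority whenever $n/\log^2 n$ exceeds a large constant times $\log r$, and the improvement is polynomial when $n\ge r^{\Omega(1)}$. Majority is therefore not optimal. Corollary~\ref{cor:few} shows that $n$ can be replaced by one more than the number of corruptions. We do not determine the optimal exponent of $n$.

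\subsection{Related Literature}

\citet{mns} meet Cleve's bound for two parties, and \citet{boo} do so for a constant number of parties of which fewer than two thirds are corrupted. Up to logarithmic factors, \citet{ht} meet it for three parties, and \citet{ao} for a constant number of parties of which fewer than three quarters are corrupted. \citet{bhlt} improve on majority against any number of corruptions when $n\le\frac12\log\log r$. These protocols equip the survivors of an abort with backup values that are correct in expectation, so that a single abort gains little. We do not try to make a single abort unprofitable. Instead, we prevent the profit from being collected $n$ times.

When a constant fraction of the parties is honest, \citet{boo} and \citet{chor} obtain bias close to $1/\sqrt r$. In our setting there may be only one honest party. \citet{bcdg} obtain fair coins from delay functions, which rest on timing assumptions that we do not make. On the negative side, \citet{bhmo} show that if $n^k\ge r$ for a constant $k$, then every protocol has bias $\Omega(1/(\sqrt r\log^k r))$.

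Detecting a party by correlating its private randomness with the behavior of a coalition is the method of fingerprinting codes \citep{bs,tardos,su}, and our scores are of this kind. The roles are reversed here: the party to be traced is the honest one, and the coalition knows the fingerprints of all the others. False accusations cannot be avoided, so the protocol must make them cheap.

With \citet{bdpz} we share the design principle described above and the device of a geometric ladder. Our calibration condition is an analogue of theirs, and our proofs do not use their theorems.

\section{Model}\label{sec:model}

There are $n\ge2$ parties, who communicate in synchronous rounds over a broadcast channel. An adversary corrupts a proper subset of them at the outset, and in each round he sees the honest messages before choosing his own. Throughout, $h$ denotes a fixed honest party. The protocol does not know $h$.

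\paragraph{Bias} In a \emph{coin-flipping protocol}, the honest parties always output a common bit, which is uniform if everybody is honest. The protocol has \emph{bias} at most $\beta$ if, against every admissible adversary, this bit is $1$ with probability in $[1/2-\beta,1/2+\beta]$.

\paragraph{The Dealer} We first work with a trusted dealer and a computationally unbounded adversary. The dealer is removed in Section~\ref{sec:real}. The parties keep a public set of \emph{active} parties, which initially contains everybody. Two operations are available.
\begin{itemize}
\item In a \emph{call}, the dealer computes an output for each active party and shows the adversary the outputs of the corrupted ones. The adversary either lets the call complete, or aborts it by naming an active corrupted party. After an abort, the honest parties receive only that name, and the named party is removed.
\item In an \emph{opening}, each active party either broadcasts the value that it was dealt or is removed. It cannot broadcast a false value.
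\end{itemize}
Honest parties are never removed, so there are fewer than $n$ removals in all.

\paragraph{Information Structures} A \emph{sign} is a uniform element of $\{-1,1\}$, and all signs are independent. An \emph{information structure} consists of a step size $M$ and mask sizes $m_1,\dots,m_n$. It is used in an \emph{iteration} of three stages.
\begin{enumerate}
\item \emph{Deal.} A call privately gives each active party $i$ a \emph{mask} $\xi_i$, the sum of $m_i$ fresh signs. If this call is aborted, the iteration is \emph{void} and ends.
\item \emph{Publish.} A second call draws a \emph{step} $X$, the sum of $M$ fresh signs, and announces $Y=X+\sum_i\xi_i$, where the sum is over the masks just dealt. If this call is aborted, the iteration is \emph{vetoed}.
\item \emph{Open.} The active parties open their masks, whether or not there was a veto.
\end{enumerate}
If the iteration is neither void nor vetoed, its \emph{move} is
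\[
Y-\sum_{i\text{ opened}}\xi_i=X+F,
\]
where $F$ is the sum of the masks that were withheld. Otherwise its move is $0$. Taking every $m_i=0$ gives \emph{full disclosure} of the step, as in the majority protocol.

\section{Fixed Information Structures}

\subsection{Calibrated Masks}

When the adversary decides on a veto, he knows at most $Y$ and the masks of the parties other than $h$. All that he learns about the step is therefore contained in $V=X+\xi_h$.

\begin{lemma}[Calibration]\label{lem:cal}
Fix the history before an iteration, and suppose that $m_h\ge1$. Let $I$ be the indicator that the iteration is vetoed. Against every adversary,
\[
\E[IX]=M\cdot\E[I\,\xi_h/m_h].
\]
\end{lemma}

\begin{proof}
Condition on the adversary's coins and on the masks of the parties other than $h$. This determines whether the iteration is void, in which case $I=0$. Otherwise $I$ is a function of $V$, which is a sum of $M+m_h$ signs. By symmetry, each of these signs has conditional mean $V/(M+m_h)$ given $V$. Hence
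\begin{equation}\label{eq:cal}
\E[X\mid V]=\frac{M}{M+m_h}\,V=M\cdot\E[\xi_h/m_h\mid V].
\end{equation}
Multiply by $I$ and take expectations.
\end{proof}

Thus $M\xi_h/m_h$ is calibrated to $X$ from the adversary's point of view. The two are independent a priori, and are tied together only by the announcement.

\subsection{The Limits of a Common Mask Size}

Large masks make vetoes less useful and withholding more useful. No common size takes care of both.

\begin{proposition}[Common Mask Size]\label{pro:fixed}
Suppose that all mask sizes equal $m\ge0$, that at least two parties are active, and that only $h$ is honest. At the cost of at most one party, the adversary can make the expected move of an iteration at least $\sqrt M/5$.
\end{proposition}

\begin{proof}
A sum $S$ of $k$ signs has $\E S^2=k$ and $\E S^4\le3k^2$, so $\E|S|\ge\sqrt{k/3}$ by H\"older's inequality. If $m\le M$, the adversary vetoes when $V<0$. By the first equality in \eqref{eq:cal}, which also holds for $m=0$, the expected move is
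\[
\frac{M}{M+m}\cdot\frac{\E|V|}{2}\ge\sqrt{M/24}.
\]
If $m>M$, one corrupted party $i$ withholds its mask when it is positive. The expected move is then $\E|\xi_i|/2\ge\sqrt{M/12}$.
\end{proof}

A walk of $r$ steps travels a distance of about $\sqrt{Mr}$, so $n$ such deviations again suggest a bias of order $n/\sqrt r$. To do better, we would like a large mask for $h$ and small masks for everybody else.

\section{Adaptive Information Structures}\label{sec:adaptive}

\subsection{A First Example: The Trace of a Veto}

Let $M=3$ and $m_h=1$. The table gives the joint distribution of the honest mask and the adversary's information.

\begin{center}
\begin{tabular}{l|ccccc}
\toprule
 & $V=-4$ & $V=-2$ & $V=0$ & $V=2$ & $V=4$\\
\midrule
$\xi_h=-1$ & $1/16$ & $3/16$ & $3/16$ & $1/16$ & $0$\\
$\xi_h=+1$ & $0$ & $1/16$ & $3/16$ & $3/16$ & $1/16$\\
\midrule
$\E[X\mid V]$ & $-3$ & $-3/2$ & $0$ & $3/2$ & $3$\\
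\bottomrule
\end{tabular}
\end{center}

An adversary who vetoes when $V<0$ has $\E[IX]=-9/16$, and so gains $9/16$. The honest party never sees the vetoed steps. It does open its mask, and $\E[I\xi_h]=-3/16$ is exactly one third of $\E[IX]$. If we add up $\xi_i/m_i$ over the vetoed iterations, we obtain a public \emph{score} for each party $i$. The adversary cannot keep gaining unless the score of $h$ keeps drifting.

\subsection{A Second Example: Framing}

A large score does not prove honesty. The adversary knows the masks of a corrupted party $i$, and by vetoing only when $\xi_i=1$ he drives up its score. It would be fatal to let the party with the largest score choose the outcome.

It is harder to frame many parties at once. If $k$ parties have masks of size one, these are all positive with probability $2^{-k}$. In $R$ iterations, the adversary can expect to see this only for $k$ up to about $\log_2R$. We therefore respond to a large score by merely doubling the party's mask size. This reduces the value of a veto if the party is honest, and it adds a bounded amount to what the party can withhold if it is not. Each doubling also makes the next one harder to obtain by framing.

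\subsection{The Ladder Protocol}

Given a budget of $R\ge2$ iterations, set
\[
\theta=\left\lceil\sqrt{10\,n\ln R}\right\rceil,\qquad
\Lambda=\lfloor\log_2(3n)\rfloor+1,\qquad
M=\left\lceil\frac{n}{\theta\Lambda}\right\rceil,\qquad
W=\left\lfloor\frac{\sqrt{MR}}{6}\right\rfloor.
\]
Here $\theta$ is the threshold for the scores, and $\Lambda$ is the number of powers of two in $[1,3n]$. In this section we assume
\begin{equation}\label{eq:regime}
\theta\Lambda\le n\qquad\text{and}\qquad W\ge16n.
\end{equation}
The other cases are easy and are treated in Section~\ref{sec:real}. By \eqref{eq:regime}, we have $M\le2n/(\theta\Lambda)$. Together with $\theta\ge2\sqrt n$ and $R\ge36W^2/M$, this gives
\begin{equation}\label{eq:params}
M^2\le n,\qquad M\Lambda(\theta+1)\le4n,\qquad R\ge80n.
\end{equation}

The parties maintain a public position $x$, which starts at $0$. The protocol runs in phases. A \emph{phase with rate $\eta$} starts by setting $m_i=1$ and $a_i=b_i=0$ for every $i\in[n]$. It then runs iterations with step size $M$ and the current mask sizes, and makes the following updates.
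\begin{itemize}
\item After an iteration that is neither void nor vetoed, $x\leftarrow x+\eta(X+F)$.
\item After a vetoed iteration, the scores of each party $i$ that opened its mask become
\[
a_i\leftarrow a_i+\xi_i/m_i,\qquad b_i\leftarrow b_i+x\,\xi_i/m_i.
\]
If now $\max(|a_i|,|b_i|)\ge\theta$, party $i$ is \emph{promoted}: $m_i$ is doubled, and $a_i$ and $b_i$ are reset to $0$.
\end{itemize}
The phase ends as soon as $|x|\ge1$, or $\sum_{i\in[n]}m_i>3n$, or
\[
T=\left\lceil\frac{24}{\eta^2M}\right\rceil
\]
iterations have been run. We call the second event an \emph{alarm}. Removed parties keep their last mask size in the sum. The score $a_i$ guards against pushing the walk to one side, and the score $b_i$ guards against holding it in the middle.

Phase $j=0,1,\dots,B$ has rate $\eta_j=2^j/W$, where $B$ is the largest index with $\eta_Bn\le1/16$. As soon as $|x|\ge1$ the protocol stops, with output $1$ if $x>0$ and $0$ otherwise. If $|x|<1$ after phase $B$, the parties make one more call for a uniform bit, and output $0$ if it is aborted.

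Since $\eta_j^2M\le1$, the total number of iterations is at most
\[
\sum_{j\ge0}\frac{25}{\eta_j^2M}=\frac{100W^2}{3M}\le R.
\]
In particular, $T\le R$ in every phase.

\begin{theorem}[Beating Majority with a Dealer]\label{thm:dealer}
Assume \eqref{eq:regime}. The ladder protocol is a coin-flipping protocol, and against an unbounded adversary who corrupts up to $n-1$ parties its bias is at most
\[
\frac{27n}{W}\le189\sqrt{\frac{n\theta\Lambda}{R}}.
\]
\end{theorem}

The proof rests on two lemmas about a single phase. Both hold conditionally on any history at the start of the phase, including the adversary's state. The first limits the effect of framing.

\begin{lemma}[Slow Climbing]\label{lem:frame}
Against every adversary, a phase raises an alarm with probability at most $1/8$.
\end{lemma}

\begin{proof}
We take a union bound over the ways of aborting and the ways of being promoted.

\medskip\noindent\emph{Step 1: Fixing the aborts.} Draw all signs in advance. For each iteration $t\le T$, draw $M$ signs for the step and a row of $3n$ signs for each party. The mask of party $i$ is the sum of the first $m_i$ signs of its row. This is well defined because $m_i\le3n$ while the phase is running.

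A \emph{schedule} specifies, for each party, whether it is removed during the phase, and if so in which iteration and stage. There are at most $(3T+1)^n\le(4R)^n$ schedules. The positions, scores and mask sizes are determined by the schedule and the signs. Every execution coincides with the one obtained from its own schedule and the same signs. The probability of an alarm is therefore at most the sum, over schedules, of the probability of an alarm when that schedule is followed regardless of the signs.

Fix a schedule. It determines which iterations are vetoed, if they are reached, and who opens a mask in them. Fewer than $n$ iterations are vetoed.

\medskip\noindent\emph{Step 2: Certifying an alarm.} A \emph{certificate} consists of a set $P\subseteq[n]$ and, for each $i\in P$, a power of two $k_i\le3n$, one of the two scores, and a direction $s_i\in\{-1,1\}$. It is \emph{valid} in an execution if every $i\in P$ is promoted from mask size $k_i$, with $s_i$ times the chosen score at least $\theta$ at that moment. Its \emph{weight} is $\mu=\sum_{i\in P}k_i$. There are at most $(4\Lambda+1)^n\le(5R)^n$ certificates.

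If there is an alarm, take the valid certificate that records the last promotion of each promoted party. The final mask sizes sum to at most $n+2\mu$, and their sum exceeds $3n$. Hence $\mu>n$.

\medskip\noindent\emph{Step 3: Bounding one certificate.} Fix a certificate of weight $\mu>n$. Let $c_{i,t}$ be $1$ if the chosen score of $i$ is $a_i$, and the position at the start of iteration $t$ if it is $b_i$. Define
\[
Q=\sum_{t}\sum_{i}s_i\,c_{i,t}\,\xi_{i,t}.
\]
The outer sum is over the vetoed iterations that are reached. The inner sum is over those $i\in P$ that open their mask $\xi_{i,t}$ in iteration $t$ and have mask size $k_i$ at its start.

Under a fixed schedule, these conditions and the coefficients $c_{i,t}$ are determined by the signs of earlier iterations. Thus $Q$ is a sum over a fixed list of at most $n\mu$ signs, each multiplied by a coefficient in $[-1,1]$ that depends only on earlier signs.

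If the certificate is valid, the terms belonging to $i$ add up to $k_is_i$ times its chosen score at promotion. Then $Q\ge\theta\mu$. By Azuma's inequality, this has probability at most
\[
\exp\left(-\frac{\theta^2\mu^2}{2n\mu}\right)\le e^{-\theta^2/2}\le R^{-5n}.
\]
Summing over schedules and certificates bounds the probability of an alarm by $(20R^2)^nR^{-5n}\le1/8$.
\end{proof}

The second lemma shows that a phase is nearly fair and is likely to decide the outcome. Its drift is of order $\eta n$, although a single step has standard deviation $\eta\sqrt M$. This is where we gain a factor $\sqrt M$ over full disclosure.

\begin{lemma}[One Phase]\label{lem:phase}
Consider a phase with rate $\eta\le1/(16n)$ that starts at $x_0\in(-1,1)$ and ends at $x_\tau$ after $\tau$ iterations. Against every adversary,
\[
|x_\tau|\le1+4\eta n,\qquad
\bigl|\E x_\tau-x_0\bigr|\le7\eta n,\qquad
\Pr[\,|x_\tau|<1\,]\le1/4.
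\]
\end{lemma}

\begin{proof}
Let $G_t$ indicate that iteration $t$ is reached and is not void, and let $I_t$ indicate that it is reached and vetoed. Put $J_t=G_t-I_t$, and set $F_t=0$ when $J_t=0$. Then
\[
x_t-x_{t-1}=\eta\,J_t(X_t+F_t).
\]
Here $X_t$ is drawn in advance for every $t\le T$, and $x_t=x_\tau$ for $t>\tau$. The step $X_t$ is independent of $G_t$ and of the history before iteration $t$.

\medskip\noindent\emph{Step 1: Bounding the withheld masks.} A party withholds at most one mask, since it is then removed. That mask has absolute value at most the party's mask size. Mask sizes never decrease, and they sum to at most $3n$ at the start of the last iteration. Therefore, in every execution,
\begin{equation}\label{eq:withheld}
\sum_t|F_t|\le3n.
\end{equation}
No move exceeds $M+3n\le4n$ in absolute value, which proves the first claim.

\medskip\noindent\emph{Step 2: Bounding the vetoes.} Let either $c_t=1$ for all $t$, or $c_t=x_{t-1}$ for all $t$. In both cases $c_t$ is determined before iteration $t$, and $|c_t|\le1$ if that iteration is reached. Hence $\E[c_tG_tX_t]=0$, and Lemma~\ref{lem:cal} gives
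\begin{equation}\label{eq:transfer}
\E\sum_tc_tJ_tX_t=-\E\sum_tc_tI_tX_t=-M\cdot\E\sum_tc_tI_t\,\frac{\xi_{h,t}}{m_{h,t}},
\end{equation}
where $m_{h,t}$ is the mask size of $h$ in iteration $t$.

Group the terms of the last sum by the value of $m_{h,t}$. There are at most $\Lambda$ groups. Party $h$ always opens its mask, so the sum of a group is the last value that $a_h$, or $b_h$, takes at that mask size before any reset. A score is smaller than $\theta$ in absolute value before each update, and changes by at most $1$. The whole sum is therefore at most $\Lambda(\theta+1)$ in absolute value, in every execution.

By \eqref{eq:params}, the quantity in \eqref{eq:transfer} is at most $4n$ in absolute value. Adding \eqref{eq:withheld}, we obtain
\begin{equation}\label{eq:drift}
\Bigl|\E\sum_tc_tJ_t(X_t+F_t)\Bigr|\le7n.
\end{equation}
The choice $c_t=1$ proves the second claim.

\medskip\noindent\emph{Step 3: Bounding the duration.} Let $N_t$ indicate that some party is removed in the second or third stage of iteration $t$. If $G_t=1$ and $N_t=0$, the move is exactly $X_t$. Hence $J_t(X_t+F_t)^2\ge(G_t-N_t)X_t^2$. We also have
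\[
\E[G_tX_t^2]=M\E G_t,\qquad X_t^2\le M^2,\qquad\sum_tN_t\le n,\qquad\sum_tG_t\ge\tau-n.
\]
Since $M\le M^2\le n$, it follows that
\[
\E\sum_tJ_t(X_t+F_t)^2\ge M(\E\tau-n)-nM^2\ge M\E\tau-2n^2.
\]
Now expand $x_t^2-x_{t-1}^2$, sum over $t$, and apply \eqref{eq:drift} with $c_t=x_{t-1}$:
\[
\E x_\tau^2\ge x_0^2-14\eta n+\eta^2M\E\tau-2\eta^2n^2.
\]
By the first claim and $\eta n\le1/16$,
\[
\eta^2M\E\tau\le\left(\frac54\right)^2+\frac{14}{16}+\frac{2}{256}<3.
\]
Markov's inequality gives $\Pr[\tau=T]\le3/(\eta^2MT)\le1/8$. A phase that ends with $|x_\tau|<1$ has either run $T$ iterations or raised an alarm. The third claim now follows from Lemma~\ref{lem:frame}.
\end{proof}

It remains to compose the phases.

\begin{proof}[Proof of Theorem~\ref{thm:dealer}]
The output is a function of public information, so the honest parties agree on it. If everybody is honest, all moves are symmetric and so is the stopping rule. The output is then uniform.

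Fix an adversary. Let $x^*$ be the final position, and let $\sigma=1$ if the output is $1$ and $\sigma=-1$ otherwise. By Lemma~\ref{lem:phase}, phase $j$ is started with probability at most $4^{-j}$. The same lemma then gives
\[
|\E x^*|\le\sum_{j\ge0}4^{-j}\cdot7\eta_jn=\frac{14n}{W}.
\]
If the walk leaves $(-1,1)$ in phase $j$, then $|\sigma-x^*|\le4\eta_jn$. If it never leaves, then $|\sigma-x^*|\le2$. The latter happens with probability at most $4^{-(B+1)}\le2^{-(B+1)}<16n/W$, by the choice of $B$. Hence
\[
\E|\sigma-x^*|\le\frac{8n}{W}+\frac{32n}{W}.
\]
The bias is $|\E\sigma|/2\le27n/W$. Finally, $W\ge32$ implies $W\ge\sqrt{MR}/7$, and $M\ge n/(\theta\Lambda)$ gives the stated bound.
\end{proof}

\section{Beyond the Dealer Model}\label{sec:real}

We now replace the dealer by cryptography. Fix $n$ and $r$, and let $\kappa$ be a security parameter. Admissible adversaries run in time polynomial in $\kappa$ and may deviate arbitrarily. We assume the following two primitives.
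\begin{enumerate}
\item \emph{Constant-round computation with identifiable abort.} There is an absolute constant $c$ such that, for any number of parties, every polynomial-time randomized functionality has a $c$-round protocol that is secure against any proper subset of corrupted parties. Security is with respect to the ideal execution in which the adversary sees his outputs first, and may then withhold the honest outputs by naming a corrupted party.
\item \emph{Digital signatures} that are perfectly correct and existentially unforgeable under chosen-message attack.
\end{enumerate}
Both follow from standard assumptions. \citet{crsw} construct the first in the plain model with $c=4$, and \citet{boo} give an earlier constant-round construction. Signatures follow from one-way functions \citep{rompel}.

We also use two known results. The first is sequential composition \citep{canetti}: replacing ideal calls, made one at a time, by protocols that securely compute them changes the outcome of an efficient attack only negligibly. The second is that, given one-way functions, the $r$-round majority protocol has bias $O(\ell/\sqrt r)$, up to a negligible term, against $\ell$ corruptions \citep{abcgm,cleve}.

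\begin{theorem}[Majority Is Not Optimal]\label{thm:main}
Assume the two primitives above. There is a constant $C$ such that for all $n,r\ge2$ there is an $n$-party coin-flipping protocol with at most $r$ rounds whose bias against up to $n-1$ corruptions is at most
\[
C\cdot\frac{n^{3/4}\,(\log r)^{1/4}\,(\log n)^{1/2}}{\sqrt r}+\mathrm{negl}(\kappa).
\]
In particular, for $\epsilon\in(0,1/2)$, bias $\epsilon+\mathrm{negl}(\kappa)$ is achievable in
\[
O\bigl(\epsilon^{-2}\,n^{3/2}\log n\,\sqrt{\log(n/\epsilon)}\bigr)
\]
rounds.
\end{theorem}

\begin{proof}
Let $R=\lfloor r/(3c+1)\rfloor$. If $R<2$, the bound exceeds $1/2$ for a suitable $C$, and one party can simply announce a random bit. Otherwise it suffices to achieve bias $O(\sqrt{n\theta\Lambda/R})$.

\medskip\noindent\emph{Step 1: The boundary cases.} If $\theta\Lambda>n$, then $\sqrt{n\theta\Lambda}>n$, and the majority protocol suffices. If $\theta\Lambda\le n$ but $W<16n$, then $\sqrt{MR}<96n$. Hence $\sqrt{n\theta\Lambda/R}\ge n/\sqrt{MR}>1/96$, and the bound is again trivial. We may therefore assume \eqref{eq:regime}.

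\medskip\noindent\emph{Step 2: The implementation.} Each call is a computation with identifiable abort among the active parties, for a functionality determined by the public state.

The functionality for the deal draws the masks and a fresh signature key pair. It gives the verification key to everybody, gives party $i$ its mask together with a signature on $(i,\xi_i)$, and discards the signing key.

The functionality for publishing takes the signed masks as inputs. If all signatures verify, it draws $X$ and announces $Y$. Otherwise it announces the first party with an invalid input, and this is treated as a veto by that party.

In an opening, each party broadcasts its signed mask, and is removed if it does not supply a valid one. The protocol takes at most $(2c+1)R+c\le r$ rounds.

\medskip\noindent\emph{Step 3: The reduction.} By sequential composition, we may treat the calls as ideal at negligible cost. Honest parties always hold valid signatures, so they are never removed.

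A corrupted party $i$ that presents a valid signature on $(i,\xi')$ with $\xi'\ne\xi_i$ has produced a forgery. This has negligible probability, since a forger can guess the iteration, use its challenge key there, and obtain the dealt signatures from its signing oracle.

In the absence of a forgery, the attack is reproduced exactly by the following adversary in the dealer model. He generates the key pairs himself, signs the corrupted masks when they are dealt, and signs the honest masks when they are opened. He turns an invalid input into a veto and an invalid opening into a withheld mask. Theorem~\ref{thm:dealer} applies to this adversary and gives the bound. The round complexity for bias $\epsilon$ follows by solving for $r$.
\end{proof}

As with majority, what matters is the number of corruptions rather than the number of parties.

\begin{corollary}[Fewer Corruptions]\label{cor:few}
Against at most $\ell$ corruptions, where $1\le\ell<n$, Theorem~\ref{thm:main} holds with $\ell+1$ in place of $n$ in both bounds.
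\end{corollary}

\begin{proof}
Let $k=\ell+1$, and compute all parameters with $k$ in place of $n$. Deal masks only to the first $k$ parties, and let the others take part in the calls without inputs. Some mask holder $h$ is honest, and there are fewer than $k$ removals.

Apart from these two facts, the analysis uses the number of parties only to count schedules in Lemma~\ref{lem:frame}. A schedule must now also list the calls aborted in the name of a party without a mask. The identity of that party does not affect positions, scores or mask sizes, so the count grows by a factor of at most $(2T+1)^k\le(4R)^k$. The union bound becomes $(80R^3)^kR^{-5k}\le1/8$.
\end{proof}

\section{Conclusion}

In the majority protocol, every abort costs the adversary one party and earns him the same reward. We have shown that this is not inherent in coin flipping. If the steps are disclosed through calibrated private signals, repeated profit leaves a public trace, and the protocol can adjust its disclosure without ever learning who is honest.

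The exponent $3/4$ balances two losses. Measured in standard deviations of one step, and ignoring logarithms, undetected vetoes gain $\sqrt{nM}$ and withheld masks gain $n/\sqrt M$. The protocol traces only the first of these. It is natural to ask whether the second can be traced as well, and what the optimal exponent of $n$ is. We also leave open whether the improvement is possible against adaptive corruptions, or from one-way functions alone.

\begin{thebibliography}{99}

\bibitem[Alon and Omri(2016)]{ao}
B.~Alon and E.~Omri. Almost-optimally fair multiparty coin-tossing with nearly three-quarters malicious. \emph{TCC}, 2016.

\bibitem[Awerbuch et~al.(1985)]{abcgm}
B.~Awerbuch, M.~Blum, B.~Chor, S.~Goldwasser, and S.~Micali. How to implement Bracha's $O(\log n)$ Byzantine agreement algorithm. Manuscript, 1985.

\bibitem[Ball et~al.(2026)]{bcdg}
M.~Ball, M.~Christ, Y.~Dodis, and R.~Garg. Fair multiparty coin tossing from minimal assumptions. \emph{EUROCRYPT}, 2026. ePrint 2026/931.

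\bibitem[Beimel et~al.(2015)]{boo}
A.~Beimel, E.~Omri, and I.~Orlov. Protocols for multiparty coin toss with a dishonest majority. \emph{Journal of Cryptology}, 2015.

\bibitem[Beimel et~al.(2018)]{bhmo}
A.~Beimel, I.~Haitner, N.~Makriyannis, and E.~Omri. Tighter bounds on multi-party coin flipping via augmented weak martingales and differentially private sampling. \emph{FOCS}, 2018. arXiv:2105.00743.

\bibitem[Bergemann et~al.(2021)]{bdpz}
D.~Bergemann, P.~Duetting, R.~Paes Leme, and S.~Zuo. Calibrated click-through auctions: An information design approach. arXiv preprint, May 2021.

\bibitem[Boneh and Shaw(1998)]{bs}
D.~Boneh and J.~Shaw. Collusion-secure fingerprinting for digital data. \emph{IEEE Transactions on Information Theory}, 1998.

\bibitem[Buchbinder et~al.(2017)]{bhlt}
N.~Buchbinder, I.~Haitner, N.~Levi, and E.~Tsfadia. Fair coin flipping: Tighter analysis and the many-party case. \emph{SODA}, 2017. arXiv:2104.08820.

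\bibitem[Canetti(2000)]{canetti}
R.~Canetti. Security and composition of multiparty cryptographic protocols. \emph{Journal of Cryptology}, 2000.

\bibitem[Ciampi et~al.(2022)]{crsw}
M.~Ciampi, D.~Ravi, L.~Siniscalchi, and H.~Waldner. Round-optimal multi-party computation with identifiable abort. \emph{EUROCRYPT}, 2022.

\bibitem[Cleve(1986)]{cleve}
R.~Cleve. Limits on the security of coin flips when half the processors are faulty. \emph{STOC}, 1986.

\bibitem[Cohen et~al.(2021)]{chor}
R.~Cohen, I.~Haitner, E.~Omri, and L.~Rotem. From fairness to full security in multiparty computation. arXiv:2105.00962, 2021.

\bibitem[Haitner and Tsfadia(2017)]{ht}
I.~Haitner and E.~Tsfadia. An almost-optimally fair three-party coin-flipping protocol. \emph{SIAM Journal on Computing}, 2017.

\bibitem[Moran et~al.(2016)]{mns}
T.~Moran, M.~Naor, and G.~Segev. An optimally fair coin toss. \emph{Journal of Cryptology}, 2016.

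\bibitem[Rompel(1990)]{rompel}
J.~Rompel. One-way functions are necessary and sufficient for secure signatures. \emph{STOC}, 1990.

\bibitem[Steinke and Ullman(2015)]{su}
T.~Steinke and J.~Ullman. Interactive fingerprinting codes and the hardness of preventing false discovery. \emph{COLT}, 2015.

\bibitem[Tardos(2008)]{tardos}
G.~Tardos. Optimal probabilistic fingerprint codes. \emph{Journal of the ACM}, 2008.

\end{thebibliography}

\end{document}
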